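\documentclass[12pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hS}{\widehat{\mathcal{S}}}
\newcommand{\D}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
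\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Sharp Quantitative Stratification and Rectifiability\\ for Harmonic Map Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the size of the quantitative singular strata of the harmonic map flow in space-time. For $H^1_\loc$-maps on a parabolic ball in $M^m\times\R$ with bounded Dirichlet-energy and Struwe-energy, we prove $\Vol(T_r(\cS^j_{\eta,r}(u)))\le Cr^{m+2-j}|\log r|^Q$ for small $r$, with $Q=0$ if $j\ge m-2$. This removes the factor $r^{-\eps}$ from the theorem of Cheeger-Haslhofer-Naber, under the same hypotheses. The result is optimal: for each $j\le m-3$ arbitrarily high powers of the logarithm occur. If $2\le j\le m-5$, the estimate without logarithm fails even for suitable weak solutions of the flow, in contrast to the elliptic theory of Naber-Valtorta. We also prove that the strata are parabolic rectifiable. As an application, for Chen-Struwe solutions into targets without harmonic two-spheres, the singular set is rectifiable with finite $(m-2)$-dimensional parabolic measure, and $\D u$ lies in weak $L^4$.
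\end{abstract}

\section{Introduction and main results}

This paper is about the size and the structure of the singular strata of the harmonic map flow, viewed as subsets of space-time. We bring the quantitative stratification theorem of Cheeger-Haslhofer-Naber \cite{CHN} into its optimal form, and we prove that the strata are rectifiable.

Let $M^m$ and $N$ be closed Riemannian manifolds, with $N$ isometrically embedded in a Euclidean space. For smooth initial data, the flow
\begin{equation}\label{hmf}
\partial_tu=\Delta u+A(u)(\D u,\D u)
\end{equation}
has a global weak solution, which Chen-Struwe \cite{CS} constructed using the monotonicity formula of \cite{Struwe}. Sizes are measured in the metric $d((x,t),(y,s))=\max\{d_M(x,y),|t-s|^{1/2}\}$. We write $P_r(X)$ for its balls, $T_r$ for its tubular neighborhoods, $\cP^j$ for its Hausdorff measures, and $\Vol=\cP^{m+2}$. The singular set of a Chen-Struwe solution has dimension at most $m$, and Lin-Wang \cite{LW} lowered this bound for targets without certain harmonic and quasi-harmonic spheres. Cheeger-Haslhofer-Naber then showed that the $r$-neighborhood of the $j$-th quantitative stratum has volume at most $C_\eps r^{m+2-j-\eps}$.

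For stationary harmonic maps, Naber-Valtorta \cite{NV1,NV2} removed the corresponding $\eps$ and proved rectifiability. For suitable weak solutions of \eqref{hmf}, Fu-Wang-Wu-Zhang \cite{FWWZ} obtained results of this kind within each time slice. Sharp estimates in space-time are known for mean curvature flow with cylindrical singularities \cite{CM,FL,HJ} and for nodal and singular sets of linear equations \cite{HKM}. Recently Koirala \cite{Koirala} announced a parabolic Reifenberg theorem for measures, with a view to applications to flows. For the space-time strata of the harmonic map flow, the estimate of \cite{CHN} has to our knowledge remained the best one.

Our goal is to decide whether the $\eps$ can be dropped. The answer depends on $j$, for a reason that has no elliptic counterpart. The monotonicity formula only sees the past, so new singularities can accumulate at a perfectly selfsimilar one from later times. We show that this costs a power of $\log r$, and nothing more.

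\subsection{Quantitative stratification for general targets}

We keep the setting of \cite{CHN}, in which no equation is assumed. Let $4R$ be less than the injectivity radius of $M$, and let $u:P_{4R}\to N$ be an $H^1_\loc$-map with
\begin{equation}\label{dirichlet}
\sup_{X_0\in P_{2R}}\ \sup_{r\le2R}\ r^{-m}\int_{P_r(X_0)}|\D u|^2\le\Lambda_1,
\end{equation}
\begin{equation}\label{struwe}
\sup_{X_0\in P_{2R}}\int_{P^-_{2R}(X_0)}|(x-x_0)\cdot\D u+2(t-t_0)\partial_tu|^2\,e^{-\frac{|x-x_0|^2}{4|t-t_0|}}\,|t-t_0|^{-\frac{m+2}2}\le\Lambda_2 .
\end{equation}
Here $P_r^-(X_0)=P_r(X_0)\cap\{t<t_0\}$, and \eqref{struwe} is computed in geodesic coordinates. Chen-Struwe solutions satisfy both bounds.

Put $u_{X,s}(\xi,\tau)=u(\exp_x(s\xi),t+s^2\tau)$ for $X=(x,t)$. A \emph{weak tangent} at $X$ is a weak $H^1_\loc$-limit of $u_{X,s_\alpha}$ with $s_\alpha\to0$. A map $\varphi\in H^1_\loc(\R^m\times\R,N)$ is \emph{backwardly selfsimilar} if it is invariant under parabolic dilations on $\{\tau<0\}$. Its \emph{spine} $V(\varphi)\subset\R^m$ consists of the translations that preserve it on $\{\tau<0\}$. It is \emph{static} if it is independent of $\tau\in\R$. Put $D(\varphi)=\dim V(\varphi)+2$ if $\varphi$ is static, and $D(\varphi)=\dim V(\varphi)$ otherwise. A backwardly selfsimilar $\varphi$ is \emph{$j$-selfsimilar} if $D(\varphi)\ge j$.

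\begin{definition}[strata]
The stratum $\cS^j_{\eta,r}(u)$ consists of those $X\in P_R$ for which
\begin{equation}\label{far}
\int_{P_1}|u_{X,s}-\varphi|^2\ge\eta
\end{equation}
for all $s\in[r,R]$ and all $(j+1)$-selfsimilar $\varphi$. The subset $\hS^j_{\eta,r}(u)$ is obtained by requiring \eqref{far} also for all backwardly selfsimilar $\varphi$ with $\dim V(\varphi)=j$.
\end{definition}

The inequality \eqref{far} is strict in \cite{CHN}, which makes no difference. As noted there, $\cS^j(u)=\bigcup_\eta\bigcap_r\cS^j_{\eta,r}(u)$ is the set of points at which no weak tangent has $D>j$.

\begin{theorem}\label{t:volume}
If $u$ satisfies \eqref{dirichlet} and \eqref{struwe}, then for all $j\ge0$ and $0<r<R$,
\begin{equation}\label{volest}
\Vol\big(T_r(\cS^j_{\eta,r}(u))\big)\le C\,r^{m+2-j}\big(1+\log\tfrac Rr\big)^Q,
\end{equation}
where $C$ and $Q$ depend only on $\eta,\Lambda_1,\Lambda_2$ and the geometry of $B_{4R}$ and $N$. If $j\ge m-2$, then \eqref{volest} holds with $Q=0$. For every $j$, it holds with $Q=0$ for $\hS^j_{\eta,r}(u)$.
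\end{theorem}

In view of \cite{NV1}, one would hope for $Q=0$ in all cases. This is false. We call a weak solution of \eqref{hmf} \emph{suitable} if it satisfies the stationarity identity and the local energy identity, as in \cite[Def.~1.1]{FWWZ}; see also \cite{Feldman,CLL}.

\begin{theorem}\label{t:examples}
Let the domain be Euclidean and $R=1$.
\begin{enumerate}
\item Let $0\le j\le m-3$ and $\dim N\ge1$. There are $\eta>0$ and $\Lambda<\infty$ such that for every integer $Q\ge1$ some map $u$ satisfies \eqref{dirichlet} and \eqref{struwe} with $\Lambda_1=\Lambda$ and $\Lambda_2=\Lambda Q$, while for some $c>0$ and all small $r$,
\[
\Vol\big(T_r(\cS^j_{\eta,r}(u))\big)\ge c\,r^{m+2-j}|\log r|^Q .
\]
\item Let $2\le j\le m-5$. There are a closed real analytic manifold $N$, a number $\eta>0$, radii $r_n\to0$ and suitable weak solutions $u_n:\R^m\times\R\to N$ of \eqref{hmf}, satisfying \eqref{dirichlet} and \eqref{struwe} uniformly in $n$, such that
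\[
r_n^{\,j-m-2}\Vol\big(T_{r_n}(\cS^j_{\eta,r_n}(u_n))\big)\to\infty .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The covering in \cite{CHN} loses a fixed factor at every scale, and in addition a power of the number of scales. Theorem \ref{t:volume} removes the first loss. Part 1 of Theorem \ref{t:examples} shows that the second is unavoidable exactly when $j\le m-3$. Part 2 does not cover smooth solutions, nor all $j\le m-3$; see Question \ref{q:open}.
\end{remark}

Although the strata can have infinite measure, they are rectifiable. We follow Mattila \cite{Mattila}. A \emph{homogeneous $j$-plane} $W$ is either horizontal, $V^j\times\{0\}$, or vertical, $V^{j-2}\times\R$. An $L$-Lipschitz graph over $W$ is a set on which $d(\pi_{W^\perp}X,\pi_{W^\perp}Y)\le L\,d(\pi_WX,\pi_WY)$. A set is \emph{parabolic $j$-rectifiable} if, in local coordinates and for every $L>0$, countably many such graphs cover $\cP^j$-almost all of it.

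\begin{theorem}\label{t:rect}
If $u$ satisfies \eqref{dirichlet} and \eqref{struwe} and $0\le j\le m$, then $\cS^j(u)$ has $\sigma$-finite $\cP^j$-measure and is parabolic $j$-rectifiable. At $\cP^j$-almost every $X\in\cS^j(u)$ all weak tangents have the same spine $V_X$. Either $\dim V_X=j$, or $\dim V_X=j-2$ and all weak tangents at $X$ are static.
\end{theorem}

\subsection{Higher regularity for certain targets}

A harmonic $l$-sphere is a nonconstant smooth harmonic map $S^l\to N$. A quasi-harmonic $l$-sphere is a nonconstant smooth critical point $\psi:\R^l\to N$ of $\int|\D\psi|^2e^{-|x|^2/4}$, with this integral finite. As in \cite{CHN}, the regularity scale and the bad set are
\[
r_u(X)=\sup\Big\{0\le r\le1:\ \sup_{P_r(X)}\big(r|\D u|+r^2|\D^2u|\big)\le1\Big\},\qquad \cB_r(u)=\{r_u\le r\}.
\]

\begin{theorem}\label{t:regularity}
Let $u:M\times\R_+\to N$ be a Chen-Struwe solution with smooth initial map $u_0$, and let $2\le k\le m$. Assume that $N$ admits no harmonic $l$-spheres for $2\le l\le k$ and no quasi-harmonic $l$-spheres for $3\le l\le k-1$. Then the singular set of $u$ is parabolic $(m-k)$-rectifiable, and
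\[
\Vol\big(T_r(\cB_r(u))\cap\{t<T\}\big)\le C\,r^{k+2}(1+|\log r|)^Q\qquad(0<r<1),
\]
with $C,Q$ depending only on $M,N,u_0,T$. One can take $Q=0$ if $k=2$, and also if $N$ admits no quasi-harmonic $k$-spheres.
\end{theorem}

\begin{corollary}\label{c:weak}
In the last two cases, the singular set has finite $\cP^{m-k}$-measure in $\{t<T\}$, the function $r_u^{-1}$ lies in $L^{k+2,\infty}(M\times(0,T))$, and $\D^iu\in L^{(k+2)/i,\infty}(M\times(0,T))$ for all $i\ge1$. In particular, if $N$ admits no harmonic two-spheres, then $\D u$ lies in weak $L^4$.
\end{corollary}

\begin{remark}
This is the endpoint of the $L^p$-estimates, $p<k+2$, of \cite{CHN}. The estimate of \cite{FWWZ} is a weak $L^3$-bound on each time slice.
\end{remark}

\textbf{Organization of the paper.} Theorem \ref{t:volume} is proved in Section \ref{s:volume}, Theorem \ref{t:rect} in Section \ref{s:rect}, and Theorem \ref{t:regularity} in Section \ref{s:regularity}. Section \ref{s:examples} contains the examples.

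\section{Volume estimates for the quantitative strata}\label{s:volume}

The outline of the proof is that of Naber-Valtorta \cite{NV1,NV2}: the energy controls the distance to planes, a discrete Reifenberg theorem gives packing estimates, and one inducts on the energy. A single-time version of the first step appears in \cite{FWWZ}. We reduce to the Euclidean Reifenberg theorem by slicing where the stratum is vertical, and by projecting where it is horizontal; for the latter compare \cite{CM}. A change of type gains a dimension, an observation also made in \cite{Koirala}. To deal with the one-sidedness of \eqref{struwe}, we use a stopping time and a covering by forward balls.

\subsection{Energy and limits}

We first reduce to a flat domain. Cover $P_R$ by finitely many small parabolic balls, and use normal coordinates on each. In such a chart the radial vector field centered at $x_0$ is $x-x_0+O(|x-x_0|^2)$. By \eqref{dirichlet}, the error contributes a convergent geometric series to the Struwe-energy. Moreover $\exp_{x_0}(s\xi)=x_0+sA\xi+O(s^2)$, with $A$ linear and almost orthogonal. Linear changes of $\xi$ preserve selfsimilarity, $\dim V$ and $D$, and the last term changes $u_{X,s}$ by $O(s)$ in $L^2$. Hence, if the charts are small depending on $\eta$, the strata with parameters $(\eta,r)$ lie in the Euclidean ones with parameters $(c\eta,2r)$. Finally, \eqref{struwe} at $(x,t+2s^2)$, together with \eqref{dirichlet}, controls $\partial_tu$ on $P_s(x,t)$.

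For $X=(x,t_X)\in\R^m\times\R$ put $Z_X=(\xi-x)\cdot\D+2(\tau-t_X)\partial_\tau$ and
\[
\cW(X;s_1,s_2)=\int_{t_X-s_1^2}^{t_X-s_2^2}\int_{B_1(x)}|Z_Xu|^2\,e^{-\frac{|\xi-x|^2}{t_X-\tau}}(t_X-\tau)^{-\frac{m+2}2}\,d\xi\,d\tau .
\]
This quantity is additive over intervals of scales. After rescaling, we may assume that $R=1$, that $u$ is defined on $P_4\subset\R^m\times\R$, and that
\begin{equation}\label{bounds}
\int_{P_s(X)}|\D u|^2+s^2|\partial_tu|^2\le\Lambda s^m,\qquad\cW(X;1,0)\le\Lambda\qquad(X\in P_2,\ s\le1).
\end{equation}
We fix $\eta$ and $0\le j\le m$, and write $\cS=\cS^j_{\eta,r}(u)$ and $\hS=\hS^j_{\eta,r}(u)$. A \emph{scale} is a power of $2$.

Let $\cC$ be the set of maps $\R^m\times\R\to N$ that satisfy \eqref{bounds} at all points and all scales, with $\cW$ integrated over the whole past. By Rellich's theorem and lower semicontinuity, $\cC$ is compact in $L^2_\loc$, and rescalings of maps as in \eqref{bounds} at scales tending to zero subconverge to elements of $\cC$. Weak tangents of elements of $\cC$ are backwardly selfsimilar and belong to $\cC$.

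For two points $X,Y$ we have $Z_X-Z_Y=(y-x)\cdot\D+2(t_Y-t_X)\partial_\tau$. Taking the commutator with $Z_X$ separates the two terms:
\begin{equation}\label{commutator}
\begin{aligned}
(y-x)\cdot\D&=2(Z_X-Z_Y)-[Z_X,Z_Y],\\
2(t_Y-t_X)\partial_\tau&=[Z_X,Z_Y]-(Z_X-Z_Y).
\end{aligned}
\end{equation}
This gives the cone-splitting principle, cf.\ \cite{CHN}. If $\varphi$ is backwardly selfsimilar about both $X$ and $Y$, then on $\{\tau<\max(t_X,t_Y)\}$ it is invariant in the direction $y-x$, and it is independent of $\tau$ there if $t_X\ne t_Y$. Indeed, \eqref{commutator} gives this before the earlier time, and dilations about the later point extend it.

\subsection{Quantitative cone-splitting}

For $v\in L^2(P_1^-)$ and $1\le k\le m$, define
\[
q_v(e)=\|e\cdot\D v\|_{H^{-1}(P_1^-)},\qquad\lambda_k(v)=\min_{\dim V=k}\ \max_{e\in V,\,|e|=1}q_v(e).
\]
Put $\lambda_k=0$ for $k\le0$ and $\lambda_{m+1}=\infty$. The numbers $\lambda_1^2\le\dots\le\lambda_m^2$ are the eigenvalues of the quadratic form $q_v^2$, and each $\lambda_k$ is $1$-Lipschitz on $L^2(P_1^-)$. For backwardly selfsimilar $\varphi$, we have $\lambda_k(\varphi)=0$ if and only if $\dim V(\varphi)\ge k$. By the compactness of $\cC$, we can fix $\kappa>0$ with the following property.
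\begin{itemize}
\item[($*$)] If $\varphi\in\cC$ is backwardly selfsimilar and $\lambda_k(\varphi)\le3\kappa$, then $\int_{P_1}|\varphi-\psi|^2<\eta$ for some backwardly selfsimilar $\psi$ with $\dim V(\psi)\ge k$. If $\varphi$ is static, then $\psi$ can be chosen static.
\end{itemize}
For a large constant $K$, put
\[
\ell_k(X,\sigma)=\lambda_k(u_{X,K\sigma}),\qquad\omega(X,\sigma)=\cW(X;2K\sigma,\sigma).
\]

\begin{lemma}[Approximating planes]\label{l:planes}
We can fix $K$ and $C$, depending only on $\eta,\Lambda,m,N$, such that the following holds for $X\in P_1$, $\sigma\le1/(4K)$ and $0\le k\le m$.
\begin{enumerate}
\item $|\ell_k(X,\sigma)-\ell_k(Y,\sigma)|\le\kappa$ for all $Y\in P_{4\sigma}(X)$.
\item If $\ell_{k+1}(X,\sigma)\ge\kappa$, then there is an affine $k$-plane $L\subset\R^m$ with
\[
\dist(y,L)^2\le C\sigma^2\,\omega(Y,\sigma)\qquad\text{for all }Y=(y,t_Y)\in P_{4\sigma}(X).
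\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{bounds} we have $\|u_{X,K\sigma}-u_{Y,K\sigma}\|_{L^2(P_1)}\le C(\Lambda,m)/K$, which gives the first claim.

For the second we may assume $k<m$. Put $v=u_{X,K\sigma}$ and work in the rescaled coordinates, where the points $Y$ lie in $\overline P_{4/K}$. On $\Omega=B_1\times(-1,-17/K^2)$ we have $K^{-2}\le t_Y-\tau\le4$, so
\[
\|Z_Yv\|^2_{L^2(\Omega)}\le C(K)\,\omega(Y,\sigma).
\]
Let $\chi(\tau)$ be a smooth cutoff that equals $1$ for $\tau\le-18/K^2$ and vanishes for $\tau\ge-17/K^2$. Since $N$ is bounded, $\|v-\chi v\|_{L^2(P_1^-)}\le\kappa/2$ for large $K$. Thus $\lambda_{k+1}(\chi v)\ge\kappa/2$. If $V$ is spanned by the first $k$ eigenvectors of $q_{\chi v}^2$, it follows that $q_{\chi v}(e)\ge\frac\kappa2\dist(e,V)$ for all $e$.

Now apply the first identity in \eqref{commutator}, for two points $Y,Y'$, to $v$. Test against $\chi\phi$ with $\phi\in C_c^\infty(P_1^-)$, and integrate by parts once in the commutator. This gives
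\[
q_{\chi v}(y-y')\le C(K)\big(\|Z_Yv\|_{L^2(\Omega)}+\|Z_{Y'}v\|_{L^2(\Omega)}\big).
\]
Choose $Y'$ to minimize $\omega(\cdot,\sigma)$ over the closed ball, and let $L=y'+V$.
\end{proof}

\begin{definition}[types]
At scale $\sigma$, a point $X$ is \emph{horizontal} if $\ell_j(X,\sigma)<\kappa$, \emph{vertical} if $\ell_{j-1}(X,\sigma)\ge2\kappa$, and \emph{mixed} otherwise.
\end{definition}

Mixed points exist only if $j\ge1$, and vertical points only if $j\ge2$. We use two more powers of two: $\rho\le1/4$, which will depend only on $m$, and $\delta\le\min(\rho,1/(8K))$, which is chosen last.

Call $X$ \emph{$\sigma$-pinched} if $X\in\cS$, $r/\delta\le\sigma\le\delta$ and $\cW(X;\sigma/\delta,\delta\sigma)\le\delta$. Call $x_0,\dots,x_k\in\R^m$ \emph{$\theta$-independent} if each has distance at least $\theta$ from the affine span of its predecessors. The \emph{forward ball} is $P^+_\sigma(Y)=B_\sigma(y)\times[t_Y,t_Y+\sigma^2)$.

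\begin{lemma}[Cone-splitting]\label{l:splitting}
If $\delta$ is small enough, depending on $\rho,\eta,\Lambda,m,N$, then the following holds.
\begin{enumerate}
\item If $X$ is $\sigma$-pinched, then $\ell_{j+1}(X,\sigma)\ge\kappa$, and $X$ is not horizontal at one of the scales $\sigma,2\sigma$ and vertical at the other. If moreover $X\in\hS$, then $X$ is not horizontal at scale $\sigma$.
\item If $P_{4\sigma}(Y)$ contains two $\sigma$-pinched points whose times differ by at least $\rho^2\sigma^2$, then $Y$ is vertical at scale $\sigma$.
\item Suppose that $Y\in\cS$ and that $P^+_\sigma(Y)$ contains two such points. Suppose that it also contains $\sigma$-pinched points $X_0,\dots,X_{j-2}$ with $x_0,\dots,x_{j-2}$ $\rho\sigma$-independent. Then $y$ lies within distance $\sigma/8$ of the affine span of the $x_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take counterexamples with $\delta\to0$, rescale by $\sigma$, and pass to a limit $\varphi\in\cC$. It is backwardly selfsimilar about every limit of pinched points. At every limit of points of $\cS$, all rescalings and all weak tangents of $\varphi$ satisfy \eqref{far} against all $(j+1)$-selfsimilar maps. The analogous statement holds for $\hS$.

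1. Center the rescalings at $X$. Both $\ell_k(X,\sigma)$ and $\ell_k(X,2\sigma)$ converge to $\lambda_k(\varphi)$, which gives the statement about types. By ($*$) we have $\lambda_{j+1}(\varphi)>3\kappa$, and $\lambda_j(\varphi)>3\kappa$ in the case of $\hS$.

2. Let $X,X'$ be the limits of the two points, with $t_X<t_{X'}$. By cone-splitting, $\varphi(\xi,\tau)=\psi(\xi-x)$ for $\tau<t_{X'}$, where $\psi$ is homogeneous of degree zero. The static map $\psi$ is the weak tangent of $\varphi$ at $X$. Hence ($*$) gives $\lambda_{j-1}(\psi)>3\kappa$. So $\ell_{j-1}(X,\sigma)\ge3\kappa$ far out in the sequence, and Lemma \ref{l:planes}(1) applies.

3. Center the rescalings at $Y$. As in 2, $\varphi$ is independent of $\tau$ for $\tau<\rho^2$. There it is homogeneous about each $x_a$, and so it is invariant along the $(j-2)$-plane $V$ spanned by the $x_a-x_0$. For counterexamples, $x_0\notin V$. A weak tangent $\psi$ of $\varphi$ at the origin is static and invariant along $V$. Blowing up the equation $(\xi-x_0)\cdot\D\varphi=0$ gives $x_0\cdot\D\psi=0$. Thus $D(\psi)\ge j+1$, a contradiction.
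\end{proof}

Call a set \emph{$\sigma$-thin} if it can be covered by $C_0\rho^{1-j}$ sets of diameter at most $\rho\sigma$. We choose $C_0=C_0(m)$ so that a subset of a ball $P_{4\sigma}(Y)$ is $\sigma$-thin in each of two cases:
\begin{itemize}
\item its projection to $\R^m$ lies within $\rho\sigma$ of a $(j-3)$-plane;
\item its projection lies within $\rho\sigma$ of a plane of dimension at most $j-1$, and its times differ by at most $\rho^2\sigma^2$.
\end{itemize}
Lemma \ref{l:planes}(2) with $k=j-1$ and Lemma \ref{l:splitting}(2) give the following for small $\delta$.

\begin{corollary}\label{c:thin}
If $Y\in P_1$ is mixed at scale $\sigma$, then the $\sigma$-pinched points in $P_{4\sigma}(Y)$ form a $\sigma$-thin set.
\end{corollary}

\subsection{Packing estimates}

For a measure $\nu$ on $\R^m$, let $\beta_\nu(z,\tau)^2=\inf_L\tau^{-k-2}\int_{B_\tau(z)}\dist(\cdot,L)^2d\nu$, where $L$ ranges over affine $k$-planes. We use the discrete Reifenberg theorem of \cite{NV1} in the following form.

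\begin{theorem}[{\cite[Thm.~1.1]{Mis}}]\label{t:reif}
Let $1\le k<m$, let $B_{r_i}(z_i)\subset B_2$ be disjoint balls, and let $\nu=\sum r_i^k\delta_{z_i}$. Suppose that
\[
\int_{B_{\tau_0}(z_0)}\int_0^{\tau_0}\beta_\nu(z,\tau)^2\,\frac{d\tau}\tau\,d\nu(z)\le J\tau_0^k
\]
for every ball $B_{\tau_0}(z_0)\subset B_2$. Then $\nu(B_1)\le C(m)(1+J^{1/2})$.
\end{theorem}

Fix a scale $s\le\delta$. For scales $\sigma\in[r/\delta,s]$ put
\[
F_\sigma=\{X\in\cS:\ \cW(X;s/\delta,\delta\sigma)\le\delta\}.
\]
These sets shrink as $\sigma$ decreases, and the points of $F_\sigma$ are $\sigma$-pinched. In the next two statements, $Y_i=(y_i,t_i)$ are finitely many points of $P_1$ at mutual distances at most $s$, and $\sigma_i\le s$ are scales.

\begin{lemma}[Spatial packing]\label{l:packing}
Let $0\le k\le m$. Assume that $d(Y_i,Y_l)=|y_i-y_l|\ge\max(\sigma_i,\sigma_l)$ for $i\ne l$. Whenever $\sigma_i<s$, assume also:
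\begin{enumerate}
\item $\ell_{k+1}(Y_i,\sigma)\ge\kappa$ for all scales $\sigma\in(\sigma_i,s]$;
\item there are points $X_{i,0},\dots,X_{i,k}\in F_{2\sigma_i}\cap P_{2\sigma_i}(Y_i)$ and an affine combination $z_i=\sum_ac_ax_{i,a}$ with $\sum|c_a|\le C(m,\rho)$ and $|z_i-y_i|\le\sigma_i/4$.
\end{enumerate}
If $\delta$ is small enough, then $\sum\sigma_i^k\le C(m)s^k$.
\end{lemma}

\begin{proof}
At most $C(m)$ indices have $\sigma_i=s$, and we discard them. We have $|z_i-z_l|\ge|y_i-y_l|/2$, so the balls $B_{\sigma_i/4}(z_i)$ are disjoint. This settles the case $k=m$. Put $\omega_i(\sigma)=\sum_a\omega(X_{i,a},\sigma)$. By hypothesis 2,
\begin{equation}\label{summable}
\sum_{\sigma_i<\sigma\le s}\omega_i(\sigma)\le C\delta .
\end{equation}
Here and below, $C$ may depend on $K$ and $\rho$, but not on $\delta$.

Call a ball in $\R^m$ \emph{crowded} if it contains at least two of the $z_i$. Suppose that $\sigma\le s$ and that $B_{\sigma/2}(z_l)$ is crowded. Every $z_i$ in this ball, including $z_l$, has $\sigma_i<\sigma$ and $d(Y_i,Y_l)<\sigma$. So Lemma \ref{l:planes}(2), applied at $(Y_l,\sigma)$, gives a $k$-plane $L$ with
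\begin{equation}\label{height}
\dist(z_i,L)^2\le C\sigma^2\omega_i(\sigma)\qquad\text{for all }z_i\in B_{\sigma/2}(z_l).
\end{equation}
If $k=0$, then \eqref{summable} and \eqref{height} exclude $\sigma/4\le|z_i-z_l|<\sigma/2$ for every scale $\sigma\le s$. Then the $z_i$ are $s/2$-separated, and we are done.

Let $0<k<m$ and $\nu=\sum\sigma_i^k\delta_{z_i}$. Let $\mathsf M<\infty$ be the supremum of $\tau^{-k}\nu(B_\tau)$ over crowded balls. For a ball $B_{\tau_0}$ with $\tau_0\le s/4$, the estimate \eqref{height} gives
\[
\int_{B_{\tau_0}}\int_0^{\tau_0}\beta_\nu^2\,\frac{d\tau}\tau\,d\nu\le C\sum_{\sigma<4\tau_0}\ \sum_{i,l}\sigma^{-k}\sigma_l^k\sigma_i^k\,\omega_i(\sigma).
\]
The inner sum runs over those $z_l\in B_{\tau_0}$ for which $B_{\sigma/2}(z_l)$ is crowded, and over $z_i\in B_{\sigma/2}(z_l)$. For each such $i$ the ball $B_{\sigma/2}(z_i)$ is crowded, so the $\sigma_l^k$ sum to at most $\mathsf M\sigma^k$. Next sum over $\sigma$ using \eqref{summable}. Finally sum over the $z_i$, which lie in the crowded ball $B_{3\tau_0}$. The result is at most $C\mathsf M^2\delta\,\tau_0^k$.

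Now apply Theorem \ref{t:reif}, after rescaling, to the $z_i$ in a crowded ball of radius $\tau\le s/8$. These points have $\sigma_i/4<\tau$. We obtain
\[
\nu(B_\tau)\le C(m)(1+C\mathsf M\delta^{1/2})\,\tau^k .
\]
The support of $\nu$ is covered by $C(m)$ balls of radius $s/8$, and a ball that is not crowded has mass at most $s^k$. Hence both $\mathsf M$ and $s^{-k}\nu(\R^m)$ are at most $C(m)(1+C\mathsf M\delta^{1/2})$. For small $\delta$ the last term can be absorbed.
\end{proof}

\begin{corollary}[Pinched families]\label{c:packing}
Assume that $d(Y_i,Y_l)\ge\max(\sigma_i,\sigma_l)$ for $i\ne l$. Whenever $\sigma_i<s$, assume that $Y_i\in F_{2\sigma_i}$, and that $Y_i$ is horizontal at all scales in $(\sigma_i,s]$ or vertical at all of them. Then $\sum\sigma_i^j\le C_1s^j$, where $C_1=C_1(m)$.
\end{corollary}

\begin{proof}
Again discard the indices with $\sigma_i=s$. Let $Y_i,Y_l$ be horizontal, and put $\theta=d(Y_i,Y_l)$. Choose a scale $\sigma\le s$ with $\theta\le\sigma\le2\theta$ and $\sigma>\max(\sigma_i,\sigma_l)$. By Lemma \ref{l:splitting}(2), $|t_i-t_l|<\rho^2\sigma^2<\theta^2$, so $\theta=|y_i-y_l|$. By Lemma \ref{l:splitting}(1), we may apply Lemma \ref{l:packing} to the horizontal points, with $k=j$ and $X_{i,a}=Y_i$.

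For the vertical points put $I_t=\{i:|t-t_i|<\sigma_i^2/2\}$. If $i,l\in I_t$, then $|t_i-t_l|<\max(\sigma_i,\sigma_l)^2$, so again $d(Y_i,Y_l)=|y_i-y_l|$. Lemma \ref{l:packing} with $k=j-2$ gives $\sum_{i\in I_t}\sigma_i^{j-2}\le C(m)s^{j-2}$. Integrate this over $t$, which ranges in an interval of length $2s^2$.
\end{proof}

\subsection{Conclusion of the argument}

We may assume that $r\le\delta$ is a scale. Let $\cX\subset\cS$ be $r$-separated. Let $\cN(E)$ be the supremum of $(r/s)^j\,\#\cY$ over all scales $s\in[r,\delta]$ and all $\cY\subset\cX$ with
\begin{equation}\label{admissible}
\diam\cY\le s,\qquad\cW(Y;s/\delta,0)<E\quad\text{for all }Y\in\cY .
\end{equation}
Then $\cN(E)$ is finite, and $\cN(E)=0$ for $E\le0$.

\begin{lemma}[Covering lemma]\label{l:covering}
For a suitable $\rho=\rho(m)$ and small $\delta$, there is $C=C(\eta,\Lambda,m,N)$ with
\[
\cN(E)\le C\,(1+|\log r|)\,\cN(E-\delta)+C .
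\]
If $\cX\subset\hS$, the logarithm can be omitted.
\end{lemma}

\begin{proof}
Take $s$ and $\cY$ as in \eqref{admissible}, and put $\sigma_*=r/\delta^2$. If $s\le\sigma_*$, then $\#\cY\le C$. So assume $s>\sigma_*$.

\medskip\noindent\textbf{Counting in one ball.}
Let $\sigma\in[\sigma_*,s]$, and let $G$ be a subset of $\cY$ contained in a ball $P_{4\sigma}(Y)$. Points of $G\setminus F_\sigma$ satisfy $\cW(\cdot\,;\delta\sigma,0)<E-\delta$. Covering them by sets of diameter $\delta^2\sigma$, we get
\begin{equation}\label{drop}
\#(G\setminus F_\sigma)\le C\,\cN(E-\delta)\,(\sigma/r)^j .
\end{equation}
A $\sigma$-thin subset of $\cY$ has at most $C_0\rho\,\cN(E)(\sigma/r)^j$ points. Consequently, if $G\cap F_\sigma$ is $\sigma$-thin, or if $\sigma=\sigma_*$, then
\begin{equation}\label{count}
\#G\le\Theta\,(\sigma/r)^j,\qquad\text{where }\Theta=C_0\rho\,\cN(E)+C\,\cN(E-\delta)+C .
\end{equation}
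We now split $\cY$ according to the type at scale $s$. By Corollary \ref{c:thin} and \eqref{count}, there are at most $\Theta(s/r)^j$ mixed points.

\medskip\noindent\textbf{Vertical points.}
Call a scale $\sigma\in(\sigma_*,s]$ \emph{good} for $Y$ if $F_\sigma\cap P_\sigma^+(Y)$ contains both of the following:
\begin{itemize}
\item two points whose times differ by at least $\rho^2\sigma^2$;
\item $j-1$ points whose projections to $\R^m$ are $\rho\sigma$-independent.
\end{itemize}
Let $\sigma_Y\in[\sigma_*,s]$ be the largest scale that is not good. By Lemma \ref{l:splitting}(2), $Y$ is vertical at all scales in $(\sigma_Y,s]$.

We claim that $F_{\sigma_Y}\cap P^+_{\sigma_Y}(Y)$ is $\sigma_Y$-thin if $\sigma_Y>\sigma_*$. If the second condition fails, then this set is empty or projects into the $\rho\sigma_Y$-neighborhood of a $(j-3)$-plane. If the first condition fails, use that $Y$ is vertical at scale $\min(2\sigma_Y,s)$. By Lemma \ref{l:planes}(2), the set then projects into the $\rho\sigma_Y$-neighborhood of a $(j-2)$-plane. This proves the claim.

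List the vertical points by decreasing $\sigma_Y$, and for equal $\sigma_Y$ by increasing time. Going through the list, select a point if it does not lie in the ball $P^+_{\sigma_Y}(Y)$ of a previously selected point $Y$. The forward balls $P^+_{\sigma_i}(Y_i)$ of the selected points cover all vertical points. Put
\[
I_t=\{i:\ \sigma_i^2/2\le t-t_i<\sigma_i^2\},
\]
and let $i<l$ belong to $I_t$. Then $t_l\ge t_i$. Indeed, this holds by the ordering if $\sigma_l=\sigma_i$, and otherwise $t_l>t-\sigma_i^2/4>t_i$. Also $t_l<t<t_i+\sigma_i^2$. Since $Y_l\notin P^+_{\sigma_i}(Y_i)$, it follows that $|y_i-y_l|\ge\sigma_i$ and $d(Y_i,Y_l)=|y_i-y_l|$.

If $\sigma_i<s$, then $2\sigma_i$ is good for $Y_i$. So Lemma \ref{l:splitting}(3) provides hypothesis 2 of Lemma \ref{l:packing} with $k=j-2$; the coefficients are bounded because of the independence. Therefore $\sum_{i\in I_t}\sigma_i^{j-2}\le C(m)s^{j-2}$ for every $t$. Integrating in $t$ gives $\sum\sigma_i^j\le C_1s^j$, after increasing $C_1(m)$. By \eqref{count}, there are at most $C_1\Theta(s/r)^j$ vertical points.

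\medskip\noindent\textbf{Horizontal points.}
Now let $\sigma_Y\le s$ be the largest scale $\sigma$ such that $\sigma=\sigma_*$, or $Y\notin F_\sigma$, or $Y$ is not horizontal at scale $\sigma$. Corollary \ref{c:packing} applies to every family of such points with $d(Y,Y')\ge\max(\sigma_Y,\sigma_{Y'})$. Call $Y$ \emph{lost} if $Y\notin F_{\sigma_Y}$.

Suppose that $Y$ is not lost and $\sigma_Y>\sigma_*$. Then $\sigma_Y<s$, and $Y$ is mixed at scale $\sigma_Y$ by Lemma \ref{l:splitting}(1). Go through the points that are not lost by decreasing $\sigma_Y$, and select those that are not in the ball $P_{\sigma_Y}(Y)$ of a previously selected point. By Corollaries \ref{c:thin} and \ref{c:packing} and by \eqref{count}, at most $C_1\Theta(s/r)^j$ horizontal points are not lost.

The lost points are counted one scale at a time; this is the only source of the logarithm. By Corollary \ref{c:packing}, those with $\sigma_Y=\sigma$ are covered by $C_1(s/\sigma)^j$ balls of radius $\sigma$. By \eqref{drop}, their number is at most $C\cN(E-\delta)(s/r)^j$. There are at most $1+\log_2(1/r)$ values of $\sigma$. If $\cX\subset\hS$, then no horizontal point lies in $F_s$, by Lemma \ref{l:splitting}(1), so only $\sigma=s$ occurs.

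\medskip
Adding up, we find
\[
\cN(E)\le(1+2C_1)\,\Theta+C(1+|\log r|)\,\cN(E-\delta),
\]
without the logarithm if $\cX\subset\hS$. Choose $\rho$ with $(1+2C_1)C_0\rho\le1/2$, and absorb the term containing $\cN(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:volume}]
Let $j\le m$, and let $\cX$ be a maximal $r$-separated subset of $\cS$. Iterating Lemma \ref{l:covering} gives $\cN(\Lambda+1)\le C(1+|\log r|)^Q$ with $Q=\lceil(\Lambda+1)/\delta\rceil$. Covering $P_1$ by sets of diameter $\delta$, we get $\#\cX\le Cr^{-j}(1+|\log r|)^Q$. The balls $P_{2r}(X)$, $X\in\cX$, cover $T_r(\cS)$, and \eqref{volest} follows. For $\hS$ the same argument gives $Q=0$.

Next let $j\in\{m-2,m-1\}$. Suppose that $\varphi\in H^1_\loc$ is backwardly selfsimilar with $\dim V(\varphi)\ge m-2$. For $\tau<0$ we regard it as a map on $\R^2\times\R$. There $\int_{P_s^-}|\partial_\tau\varphi|^2$ is finite and independent of $s$, so it vanishes. Then $\int_{B_s}|\D\varphi|^2$ vanishes for the same reason. Thus $\varphi$ is constant for $\tau<0$, and $D(\varphi)\ge m\ge j+1$. Hence $\cS=\hS$.

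Finally let $j\in\{m,m+1\}$. Constant maps are $(m+2)$-selfsimilar. So the Poincar\'e inequality gives $\int_{P_r(X)}|\D u|^2+|\partial_tu|^2\ge c\eta r^m$ at each point of the stratum. An $r$-separated subset therefore has at most $Cr^{-m}$ points. For $j\ge m+2$ there is nothing to prove.
\end{proof}

\section{Rectifiability of the strata}\label{s:rect}

We keep the notation of Section \ref{s:volume}, now with $\cS=\bigcap_r\cS^j_{\eta,r}(u)$. We use the theorem of Azzam-Tolsa \cite{AT}: if $E\subset\R^m$ is measurable with $\cH^k(E)<\infty$, and $\mu=\cH^k|_E$ satisfies $\int_0^1\beta_\mu(y,\tau)^2\,d\tau/\tau<\infty$ for $\mu$-almost every $y$, then $E$ is $k$-rectifiable.

\begin{proof}[Proof of Theorem \ref{t:rect}]
It suffices to treat $\cS$. At every point, $\cW(X;s,0)\to0$ as $s\to0$. So $\cS$ is a countable union of Borel sets $A$ for each of which there is a scale $s\le\delta$ with $\diam A\le s$ and $\cW(\cdot\,;s/\delta,0)<\delta$ on $A$. Lemma \ref{l:covering} gives $\cN(\delta)\le C$, uniformly in $r$ and $\cX$. Hence
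\begin{equation}\label{ahlfors}
\cP^j(G)\le C\sigma^j\qquad\text{if }G\subset A,\ \diam G\le\sigma\le s .
\end{equation}
This proves $\sigma$-finiteness. Note that the points of $A$ are pinched at all scales $\sigma\le s$.

\medskip\noindent\textbf{Step 1: the type stabilizes.}
Let $A'\subset A$ consist of the points that are mixed at infinitely many scales. Let $\mathsf M$ be the best constant in \eqref{ahlfors} for subsets of $A'$. Take $G\subset A'$ with $\diam G\le\sigma\le s$. For $Y\in G$, let $\sigma_Y\le\sigma$ be the largest scale at which $Y$ is mixed. By Lemma \ref{l:splitting}(1), the type of $Y$ is constant on $(\sigma_Y,\sigma]$.

Selecting by decreasing $\sigma_Y$, cover $G$ by countably many balls $P_{\sigma_i}(Y_i)$ with $d(Y_i,Y_l)\ge\max(\sigma_i,\sigma_l)$. Corollaries \ref{c:thin} and \ref{c:packing} give
\[
\cP^j(G)\le C_0\rho\,\mathsf M\sum\sigma_i^j\le C_0C_1\rho\,\mathsf M\sigma^j\le\tfrac12\mathsf M\sigma^j .
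\]
So $\mathsf M=0$.

We now discard a null set, subdivide, decrease $s$, and use Egorov's theorem. We may then assume that $A$ is compact, that $\cW(\cdot\,;\sigma,0)\to0$ uniformly on $A$ as $\sigma\to0$, and that either all points of $A$ are horizontal at all scales $\sigma\le s$, or all are vertical. Put $k=j$ in the first case and $k=j-2$ in the second. In both cases $\ell_{k+1}\ge\kappa$ on $A$, so all weak tangents at points of $A$ have $\dim V\le k$. The uniform convergence has the following consequence.
\begin{itemize}
\item[($**$)] If $X\in A$, $s_\alpha\to0$ and $u_{X,s_\alpha}\to\varphi$, then $\varphi$ is backwardly selfsimilar about every limit $Y$ of points in the corresponding rescalings of $A$. In particular $y\in V(\varphi)$.
\end{itemize}

\noindent\textbf{Step 2: the spine is unique.}
We claim that at almost every $X\in A$ all weak tangents have the same $k$-dimensional spine $V_X$. This is clear for $k=0$, so let $k\ge1$. The condition says that $q_{u_{X,\sigma}}\to0$ on some $k$-plane as $\sigma\to0$. It defines an analytic, hence measurable, set. If the claim fails, we may thus shrink $A$ so that $\cP^j(A)>0$ and the condition fails everywhere on $A$.

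We first find a compact subset of $A$ that projects isometrically onto a set $E\subset\R^m$ with $\cH^k(E)>0$ and $\cH^k(E\cap B_\tau)\le C\tau^k$ for all balls. In the horizontal case $A$ itself will do, by the proof of Corollary \ref{c:packing} and by \eqref{ahlfors}.

In the vertical case we use a time slice $A_t$. By Lemma \ref{l:packing}, a $\sigma$-separated subset of $A$ has at most $C(\tau/\sigma)^k$ points if its times differ by less than $\sigma^2$ and its projection lies in a ball of radius $\tau\ge\sigma$. This gives the upper bound for every slice. Suppose that $\cH^k(A_t)=0$ for all $t$. Fix a maximal $\sigma$-separated subset $\cX_\sigma$ of $A$, and let $n_\sigma(t)$ count its points with $|t_Y-t|<\sigma^2/2$. Cover $A_t$ by finitely many open balls whose radii $\tau_i$ have $\sum\tau_i^k$ small. By compactness, for small $\sigma$ these balls contain the projections of all the points counted. Hence $\sigma^kn_\sigma(t)\to0$ for every $t$, and these functions are uniformly bounded. It follows that
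\[
\sigma^j\,\#\cX_\sigma=\int\sigma^kn_\sigma(t)\,dt\to0,
\]
which contradicts $\cP^j(A)>0$. So some slice has positive measure.

Let $\mu=\cH^k|_E$, and write $Y'$ for the chosen lift of $y'\in E$. Lemma \ref{l:planes}(2) gives
\[
\beta_\mu(y,\sigma)^2\le C\sigma^{-k}\int_{B_\sigma(y)}\omega(Y',\sigma)\,d\mu(y').
\]
Integrating over $y$ and summing over the scales $\sigma\le s$, we obtain $\sum_\sigma\int\beta_\mu(y,\sigma)^2d\mu\le C\mu(E)$. So $E$ is $k$-rectifiable, and at some point $x\in E$ the blowups of $\mu$ converge to $\cH^k$ on a $k$-plane $V$. By ($**$), every weak tangent at the lift of $x$ is invariant along $V$, so its spine equals $V$. This is a contradiction.

\medskip\noindent\textbf{Step 3: graphs.}
Let $X\in A$ be a point as in Step 2. Put $W_X=V_X\times\{0\}$ in the horizontal case and $W_X=V_X\times\R$ in the vertical case. Let $Y_\alpha\in A\setminus\{X\}$ tend to $X$. Rescale at $X$ by $d(X,Y_\alpha)$, and pass to limits $\varphi$ and $Y$. By ($**$), $y\in V_X$. In the horizontal case we also have $t_Y=0$. Otherwise, by cone-splitting, $\varphi$ would have a static weak tangent with $D=j+2$ at the earlier of the points $0$ and $Y$, and both are limits of points of $\cS$. Therefore
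\[
\dist(Y-X,W_X)=o(d(X,Y))\qquad\text{as }Y\to X\text{ in }A .
\]
Given $L>0$, split the set of such $X$ into countably many pieces of small diameter, on each of which $W_X$ is nearly constant and the error term is small compared with $L\,d(X,Y)$. Each piece is an $L$-Lipschitz graph.

Finally, a vertical graph is bi-Lipschitz to its projection to $W$. So almost all of its points project to Lebesgue density points, with respect to parabolic balls. At such a point, every blowup of $A$ contains points at all positive times. By ($**$) and cone-splitting, every weak tangent there is static.
\end{proof}

\section{Higher regularity for certain targets}\label{s:regularity}

Let $u$ and $N$ be as in Theorem \ref{t:regularity}. Since $u$ is smooth for a short time, we may work on finitely many small parabolic balls on which \eqref{dirichlet} and \eqref{struwe} hold. We use the $\eps$-regularity lemma \cite[Lemma 3.1]{CHN}: there are $\eps,c>0$ such that, for small $s$,
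\begin{equation}\label{epsreg}
\int_{P_1}|u_{X,s}-\varphi|^2<\eps\ \text{ for some $(m-k+1)$-selfsimilar }\varphi\quad\Longrightarrow\quad r_u(X)\ge cs .
\end{equation}

\begin{lemma}\label{l:epsreg}
If $N$ also admits no quasi-harmonic $k$-spheres, then \eqref{epsreg} holds, with smaller constants, for all backwardly selfsimilar $\varphi$ with $\dim V(\varphi)\ge m-k$.
\end{lemma}

\begin{proof}
Otherwise there are rescalings $u_\alpha$, at scales tending to zero, that converge to some $u_\infty\in\cC$ and have $r_{u_\alpha}(0)\to0$, where $u_\infty=\psi(\xi'/\sqrt{-\tau})$ on $P_1^-$ with $\xi'\in\R^k$. Blowing up the equation $2\tau\partial_\tau u_\infty=-\xi\cdot\D u_\infty$ shows that the weak tangents of $u_\infty$ at points of $P_1^-$ are static. Hence they are $(m-k+2)$-selfsimilar. By \eqref{epsreg}, the convergence is smooth in $P_1^-$.

So $\psi$ is a smooth critical point of the weighted energy, which is finite since $\D u_\infty\in L^2(P_1^-)$. By assumption $\psi$ is constant. Then the weak tangents of $u_\infty$ at the origin are $m$-selfsimilar, and \eqref{epsreg} bounds $r_{u_\alpha}(0)$ from below. This is a contradiction.
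\end{proof}

\begin{proof}[Proof of Theorem \ref{t:regularity} and Corollary \ref{c:weak}]
By \eqref{epsreg}, locally $\cB_r(u)\subset\cS^{m-k}_{\eta,Cr}(u)$ for some $\eta>0$. Under the hypothesis of Lemma \ref{l:epsreg}, we even have $\cB_r(u)\subset\hS^{m-k}_{\eta,Cr}(u)$. The singular set is $\bigcap_r\cB_r(u)$. Now apply Theorems \ref{t:volume} and \ref{t:rect} with $j=m-k$, noting that $j=m-2$ if $k=2$.

When $Q=0$, the volume estimate bounds the measure of the singular set and the distribution function of $r_u^{-1}$. Interior estimates give $|\D^iu|\le C_ir_u^{-i}$, and the corollary follows.
\end{proof}

\section{Examples with a logarithmic loss}\label{s:examples}

In both examples, $\eta$ comes from the following observation. Suppose that maps converge in $L^2(P_1)$, and that their distances from the $(j+1)$-selfsimilar maps tend to zero. Then the limit is either invariant in $P_1^-$ along a $(j+1)$-plane, or it is independent of time in $P_1$ and invariant along a plane of dimension at least $j-1$.

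\subsection{Maps with bounded energy}

\begin{proof}[Proof of Theorem \ref{t:examples}, part 1]
Write $\R^m=\R^k\times\R^j$ with coordinates $(x,z)$, where $k\ge3$. Let $\psi:\R^k\to N$ be smooth and nonconstant, and constant outside $B_{1/2}$. Define
\[
\Gamma=\Big\{\sum_{a=1}^p16^{-i_a}:\ 0\le p\le Q,\ 1\le i_1<\dots<i_p\Big\},\qquad h(t)=\dist(t,\Gamma),
\]
and $u(x,z,t)=\psi\big(x/\sqrt{h(t)}\big)$. The set $\Gamma$ is closed, and it accumulates only from the right. All constants $C$ below are independent of $Q$.

The part of $\Gamma$ in an interval $I$ of length $s^2$ is covered by $C2^l$ intervals of length $16^{-l}s^2$, for each $l\ge0$. Hence $\int_Ih^{-1/2}\le Cs$. The derivatives of $u$ vanish for $|x|\ge\sqrt h$, and they satisfy $|\D u|\le Ch^{-1/2}$ and $|\partial_tu|\le Ch^{-1}$. Let $\varrho$ be the distance from a point $X_0$ to $\Sigma=\{0\}\times\R^j\times\Gamma$. Treating the cases $s\le\varrho/2$ and $s>\varrho/2$ separately, and using $k\ge3$, we get
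\begin{equation}\label{morrey}
\int_{P_s(X_0)}|\D u|^2+s^2|\partial_tu|^2\le Cs^m\min(1,s/\varrho)^2 .
\end{equation}
This proves \eqref{dirichlet}.

The kernel in \eqref{struwe} is at most $Cs^{-m-2}$ outside $P_{s/2}(X_0)$. So it suffices to sum
\[
e(s)=s^{-m-2}\int_{P_s^-(X_0)}|Z_{X_0}u|^2
\]
over the scales $s$. By \eqref{morrey}, each term is at most $C$, and the terms with $s\le\varrho$ have sum at most $C$. Let $s>\varrho$, and let $t_*=\sum16^{-i_a}$ be a point of $\Gamma$ nearest to $t_0$. We omit the at most $2Q$ scales for which some $16^{-i_a}$ lies in $(s^2,5s^2)$.

Let $t'$ be the sum of the terms of $t_*$ that exceed $s^2$. Put $X'=(0,z_0,t')$ and $\theta=d(X_0,X')/s$. For $t'-2s^2<t<t'$ we have $h(t)=t'-t$, and so $Z_{X'}u=0$. For $t'\le t\le t_0$, the derivatives of $u$ vanish unless $|x|\le\theta s$. On $P_s^-(X_0)$ it follows that
\[
|Z_{X_0}u|\le C\big(\theta s|\D u|+\theta^2s^2|\partial_tu|\big).
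\]
Since $\theta\le3$, the bound \eqref{morrey} gives
\[
e(s)\le C\theta^2\le Cs^{-2}\Big(\varrho^2+\sum_{16^{-i_a}\le s^2}16^{-i_a}\Big).
\]
Summing over $s$ proves \eqref{struwe} with $\Lambda_2=CQ$.

The rescalings of $u$ at points of $\Sigma$ have the form $\psi(x/\sqrt{\tilde h(t)})$, where $\tilde h$ is $1$-Lipschitz, $\tilde h(0)=0$ and $\int_{-1}^1\tilde h^{-1/2}\le C$. These maps form a compact family in $L^2(P_1)$. None of them is independent of time, or invariant in $P_1^-$ along a direction in $\R^k$. Every $(j+1)$-plane contains such a direction. So there is $\eta>0$, independent of $Q$, with $\Sigma\cap P_1\subset\cS^j_{\eta,r}(u)$ for all $r$.

For $r=4^{-l}$, the set $\Gamma$ contains $\binom lQ$ points at mutual distances at least $r^2$. Hence $\Vol(T_r(\Sigma\cap P_1))\ge c\binom lQr^{m+2-j}$.
\end{proof}

\subsection{Suitable weak solutions}

We use the fact that the flow can leave an unstable cone in more than one way, cf.\ \cite{Coron,GR}. Here it leaves with alternating signs on the squares of a grid, and the grid becomes coarser as time goes on. At a time of order $L^2$ there are of order $L^{-2}$ corners per unit area. So each generation of corners contributes a definite amount to the stratum.

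\begin{proof}[Proof of Theorem \ref{t:examples}, part 2]
\textbf{Step 1: reduction to a scalar equation.}
Let $k=m-j\ge5$, and use coordinates $(x,y,z)\in\R^k\times\R^2\times\R^{j-2}$. Let $N=S^{k-1}\times(\R/2\pi\Z)^2$ with the metric
\[
\tfrac{2a}{k-1}(3+\cos v+\cos w)\,g_{S^{k-1}}+dv^2+dw^2,
\]
where $a=a(k)$ is fixed below. Let $v,w$ be functions of $(|x|,y,t)$. The map $u=(x/|x|,v,w)$ solves \eqref{hmf} on $\{x\ne0\}$ if both $v$ and $w$ solve
\begin{equation}\label{scalar}
\partial_tv=\Delta v+a|x|^{-2}\sin v .
\end{equation}
Suppose that they do so for all $t\in\R$, with $|v|,|w|\le\pi$. Interior estimates give $|\D u|\le C/|x|$ and $|\partial_tu|\le C/|x|^2$, together with the corresponding higher bounds. So $u\in H^1_\loc$.

Cutting off at $|x|\approx\theta$ produces errors $O(\theta^{k-4})$ in the weak equation, the stationarity identity and the local energy identity. Hence $u$ is a suitable weak solution. The gradient bound gives \eqref{dirichlet}, and it bounds Struwe's monotone quantity at all points and scales. The monotonicity formula then gives \eqref{struwe}. These bounds depend only on $m$ and $k$, and they also hold for all rescalings of $u$.

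\medskip\noindent\textbf{Step 2: barriers.}
For small $\eps>0$ put $f=(|x|^2+\eps^2)^{-1}$, and consider
\begin{equation}\label{regularized}
\partial_tv=\Delta v+af\sin v\qquad\text{on }\R^k\times\R^2\times(0,\infty).
\end{equation}
The initial data will depend only on $y$ and satisfy $|v(\cdot,0)|\le\eps$. There is a unique bounded solution. It is radial in $x$, satisfies $|v|\le\pi$, and depends continuously on the data.

Call $v$ \emph{$L$-odd} if it is odd under reflection in each of the lines $y_1\in L\Z$ and $y_2\in L\Z$. This property is preserved by the equation, and $L$-odd solutions obey the comparison principle over the square $\Box_L=(0,L)^2$. Since $\Delta f\le0$, the functions $\eps+atf$ and $\eps+\frac a2y_1(L-y_1)f$ are barriers. So an $L$-odd solution satisfies
\begin{equation}\label{upper}
|v|\le\eps+a\min(t,L^2)\,|x|^{-2}.
\end{equation}
In particular $|v|\le1/4$ for $|x|\ge bL$, where $b=\sqrt{8a}$. The bound with $t$ alone holds for all solutions.

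Next we prove a spreading estimate of the kind familiar for reaction-diffusion equations \cite{AW}. Put
\[
\zeta_{\varrho,y_0}=\big(1-\varrho^{-2}(|x-2\varrho e_1|^2+|y-y_0|^2)\big)_+^2 .
\]
Let $\varrho$ and $y_0$ depend on time, with $|\dot\varrho|+|\dot y_0|\le1/\varrho$. Direct computation gives
\[
\varrho^2(\partial_t-\Delta)\zeta\le(4k+28)\zeta^{1/2}-8\le c_k\zeta\qquad\text{where }\zeta>0,
\]
with $c_k=(4k+28)^2/32$. If $\varrho\ge\eps$, then $f\ge1/(10\varrho^2)$ on the support of $\zeta$. We fix $a=20(c_k+1)$.

Let $v\le v'$ be solutions over $\Box_L$, with $|v|\le1/4$ for $|x|\ge\varrho_0$, where $\varrho_0\ge\eps$. Call $(\varrho,y_0)$ \emph{admissible} if $\varrho\ge\varrho_0$, $y_0\in\Box_L$ and $\dist(y_0,\partial\Box_L)\ge2\varrho$. On the support of an admissible $\zeta$, wherever $g=v'-v\le1/2$, we have
\[
(\partial_t-\Delta)g\ge\tfrac a2fg\ge(c_k+1)\varrho^{-2}g .
\]
By the maximum principle, an inequality $g\ge H(t)\zeta_{\varrho,y_0}$ therefore persists along admissible paths, as long as $H\le1/2$ and $\dot H\le H/\varrho^2$.

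The admissible pairs form a convex set, and any two can be joined in time $2L^2$. First let $H$ grow to $1/2$, and then move $\zeta$. With $p(s)=(se_1,(s,s))$, we obtain the following.
\begin{itemize}
\item[($\dagger$)] Suppose that $g\ge H_0\zeta_{\varrho_0,y_0}$ at time $t_0$, for an admissible pair and some $H_0\in(0,1/2]$. If $t_0+\varrho_0^2\log(1/H_0)\le L^2$, then $g(p(s),t)\ge1/2$ for all $s\in[2\varrho_0,L/2]$ and $t\ge3L^2$.
\end{itemize}
Let $w$ be the solution with initial value $\eps$. The same subsolutions, starting from $\varrho=H=\eps$ and with no square, show that
\begin{equation}\label{wlower}
w\ge1/2\qquad\text{if }2\le|x|\le\sqrt t .
\end{equation}

\noindent\textbf{Step 3: a hierarchy of grids.}
Put $\gamma_i=2^{-i}/10$ and $L_1=100$. We construct $L_2,L_3,\dots$, where $L_{i+1}\ge8bL_i$ is an integer multiple of $L_i$. Write $J_1=[1,L_1/2]$ and $J_{i+1}=[2bL_i,L_{i+1}/2]$. For every $n$ and all small $\eps$, there will be $L_i$-odd solutions $v^i$ of \eqref{regularized}, $1\le i\le n$, such that:
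\begin{enumerate}
\item[(a)] $v^{i+1}\ge v^i$ over $\Box_{L_{i+1}}$;
\item[(b)] $|v^{i+1}-v^i|\le\gamma_i$ if $|x|\ge1$ and $t\le4L_i^2$;
\item[(c)] $v^i(p(s),t)\ge1/4$ if $s\in J_i$ and $t\ge3L_i^2$.
\end{enumerate}
Let $\chi_L$ be the $L$-odd function that equals $1$ on $\Box_L$. Let $v^1$ have initial value $\eps\chi_{L_1}$. Then (c) follows from ($\dagger$) with $v=0$ and $\varrho_0=H_0=\eps$.

Given $v^i$, let $L\ge8bL_i$ be a multiple of $L_i$, so that $v^i$ is also $L$-odd. For $\alpha\in[0,1]$, let $v_\alpha$ have initial value $(1-\alpha)v^i(\cdot,0)+\alpha\eps\chi_L$. Over $\Box_L$ we have $v_\alpha\ge v^i$, and $v_\alpha\ge0$ if $\alpha=1$. On the other hand, by (c) and oddness, $v^i\le-1/4$ at a point over $\Box_L$ with $|x|\ge1$ and $t=3L_i^2$. By the intermediate value theorem, we can choose $\alpha$ such that $g=v_\alpha-v^i$ satisfies
\[
\sup\{|g|:\ |x|\ge1,\ t\le4L_i^2\}=\gamma_i .
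\]
Put $v^{i+1}=v_\alpha$. Then (a) and (b) hold with $L_{i+1}=L$.

Take a point over $\Box_L$, with $|x|\ge1$ and $t\le4L_i^2$, at which $g\ge\gamma_i/2$. If $\eps\le\gamma_n/8$, then \eqref{upper} gives $t\ge\gamma_i|x|^2/(8a)$ at this point. So $t$ is bounded below and $|x|$ is bounded above. Since $g$ vanishes over $\partial\Box_L$, interior gradient estimates bound $\dist(y,\partial\Box_L)$ from below. All these bounds are independent of $L$ and $\eps$.

On $\{|x|>1/2\}\times\Box_L$, the function $g\ge0$ solves a linear heat equation whose potential is bounded by $4a$. By the parabolic Harnack inequality, $g\ge H_0\zeta_{\varrho_0,y_0}$ at time $5L_i^2$, for some admissible pair with $\varrho_0=bL_i$. Here $H_0\in(0,1/2]$ is independent of $L$ and $\eps$. We can therefore choose $L_{i+1}=L$ so large that ($\dagger$) applies. As $|v^i|\le1/4$ for $|x|\ge bL_i$, this gives (c) for $v^{i+1}$.

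\medskip\noindent\textbf{Step 4: the strata.}
Fix $n$ and let $\eps\to0$. Along a subsequence, $v^n$ and $w$ converge to solutions $v$ and $w$ of \eqref{scalar} on $\{x\ne0,\ t>0\}$. By \eqref{upper}, they extend by zero to smooth solutions on $\{x\ne0\}\times\R$. Let $u$ be the suitable weak solution from Step 1. For $i\le n$ put
\[
\Sigma_i=\{0\}\times2L_i\Z^2\times\R^{j-2}\times[3L_i^2,4L_i^2].
\]
Let $X=(0,y_0,z_0,t_0)\in\Sigma_i$ and $s\ge10$. We show that $u_{X,s}$ has a definite lack of symmetry.

If $s\ge4L_i$, then \eqref{wlower} shows that at $|x|=s/2$ we have $w=0$ at time $t_0-s^2/2$, and $1/2\le w\le\pi$ at time $t_0+s^2/2$.

If $s\le4L_i$, pick $s'\in J_1\cup\dots\cup J_i$ with $s/(40b)\le s'\le s/10$. Consider $v$ as a function of $y-y_0$, at $|x|=s'$ and $t=t_0$. By (a), (b), (c) and the $2L_i$-periodicity of $v^i$, we have $3/20\le v\le\pi$ at $(s',s')$, and $|v|\le1/10$ on the two coordinate axes. Every line through $(s',s')$ meets one of these axes within distance $\sqrt2s'$.

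The maps $u_{X,s}$ are uniformly smooth away from $\{x=0\}$, so these properties pass to limits. Consequently, no limit of such maps is both independent of time in $P_1$ and invariant along a direction in the $y$-plane. Moreover, every limit has first component $x/|x|$. So a plane along which it is invariant lies in the $j$-plane $\{x=0\}$, and if such a plane has dimension at least $j-1$, it contains a direction in the $y$-plane. Thus there is $\eta>0$, independent of $n$ and $i$, such that \eqref{far} holds for all $X\in\Sigma_i$, all $s\ge10$ and all $(j+1)$-selfsimilar $\varphi$.

Finally put $L=3L_n$. The $1$-neighborhoods of the sets $\Sigma_i\cap P_L$ are disjoint, and each has volume at least
\[
c\,(L/L_i)^2\,L^{j-2}\,L_i^2=cL^j .
\]
Hence $u_n=u_{0,L}$ and $r_n=10/L$ satisfy $\Vol(T_{r_n}(\cS^j_{\eta,r_n}(u_n)))\ge c\,n\,r_n^{m+2-j}$.
\end{proof}

These solutions are singular along $\{x=0\}$ at all times. We have not been able to decide the following.

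\begin{question}\label{q:open}
For $j\le m-3$, does \eqref{volest} hold with $Q=0$ for smooth solutions, or for Chen-Struwe solutions with smooth initial data? Does it hold with $Q=0$ for suitable weak solutions when $j\le1$ or $j\in\{m-4,m-3\}$?
\end{question}

\end{document}
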